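\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs,esint,enumerate}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Car}{Car}

\swapnumbers\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}

\title[Spectral asymptotics on rough surfaces]{Exact spectral asymptotics for the double layer potential on rough surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The singular values of a commutator in Connes' quantised calculus decay like $n^{-1/d}$ precisely when its symbol has a gradient in $L^d$. We prove a theorem of this kind in which the object being differentiated is the space itself. For a class of domains in $\R^{d+1}$, $d\geq2$, that includes all bounded Lipschitz domains with connected boundary, the eigenvalues of the Neumann--Poincar\'e operator are $O(n^{-1/d})$ if and only if the boundary has curvature in $L^d$. In that case the positive and the negative eigenvalues obey exact Weyl laws, with no further regularity. We also characterise $\ell^p$ summability of the eigenvalues, and show that among these Lipschitz domains the ball alone has the fastest decay.
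\end{abstract}

\maketitle

\section{Introduction}

The quantised calculus \cite{Connes} measures the smoothness of a function $b$ by the singular values $a_n([T,b])$ of its commutator with a singular integral $T$. In dimension $d\geq2$, the best decay available to a non-constant function is $n^{-1/d}$, and it occurs exactly when $\nabla b\in L^d$ \cite{CST,JW,RS}. For the Euclidean Riesz transforms, $n^{1/d}a_n$ has a limit \cite{FSZ}. Hyt\"onen extended the characterisation to Ahlfors regular spaces with a Poincar\'e inequality \cite{Hyt:Sp}, and showed that there the lower and upper limits of $n^{1/d}a_n$ are both comparable to the Sobolev norm of $b$ \cite{Hyt:rough}.

In these results the space is given, and the spectrum detects the regularity of a function on it. We ask whether the same decay can detect the regularity of the space. There is a classical operator for which this question is of interest in its own right. Let $\Omega\subset\R^{d+1}$ be a bounded open set with boundary $\Gamma$, surface measure $\sigma$ and outer unit normal $\nu$. The \emph{double layer} or \emph{Neumann--Poincar\'e operator} is
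\begin{equation*}
 Kf(x):=\frac1{\omega_d}\,\mathrm{p.v.}\!\int_\Gamma
 \frac{\pair{y-x}{\nu(y)}}{|x-y|^{d+1}}f(y)\ud\sigma(y),
\end{equation*}
where $\omega_d$ is the area of the unit sphere $\mathbb S^d$. It is self-adjoint on $H^{1/2}(\Gamma)$ with the energy norm. Its spectrum is that of Poincar\'e's quotient
\begin{equation*}
 \frac12-\frac{\int_\Omega|\nabla u|^2}{\int_{\R^{d+1}}|\nabla u|^2},
 \qquad u\text{ harmonic off }\Gamma;
\end{equation*}
see \cite{KPS}. When $K$ is compact on this space, we list its non-zero eigenvalues with multiplicity so that $|\lambda_1|\geq|\lambda_2|\geq\ldots$, and we put $\lambda_n=0$ if the list has ended.

We call $\Omega$ \emph{admissible} if $\Gamma$ is Ahlfors $d$-regular and supports the $d$-Poincar\'e inequality, and both $\Omega$ and its exterior satisfy the corkscrew condition (see Section \ref{sec:prelim}). Bounded Lipschitz domains with connected boundary are admissible. So are images of a ball under bi-Lipschitz maps of $\R^{d+1}$ and, by \cite{TaTo}, bounded two-sided chord-arc domains.

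Below, $S^{p,q}$ is the class of operators with $\{a_n\}\in\ell^{p,q}$, and $\dot M^{1,d}(\Gamma)$ is the Haj\l{}asz--Sobolev space. If $\nu\in\dot M^{1,d}(\Gamma)$, its approximate tangential derivative $A_x$ exists almost everywhere and belongs to $L^d$. This is the shape operator, equal to the identity on the unit sphere.

\begin{theorem}\label{thm:main}
Let $d\geq2$ and let $\Omega\subset\R^{d+1}$ be admissible. The following are equivalent:
\begin{enumerate}[\rm(1)]
 \item $K$ is compact on $H^{1/2}(\Gamma)$ and $|\lambda_n|=O(n^{-1/d})$;
 \item $K$ extends to an operator of class $S^{d,\infty}(L^2(\sigma))$;
 \item $\nu\in\dot M^{1,d}(\Gamma)$.
\end{enumerate}
If they hold, then
\begin{equation}\label{eq:Weyl}
 \lim_{t\to0}t^d\,\#\{n:\pm\lambda_n>t\}=C_\pm:=
 \frac{1}{d(2\pi)^d}\int_\Gamma\int_{\substack{\xi\in T_x\Gamma\\|\xi|=1}}
 \Big(\frac{\tr A_x-\pair{A_x\xi}{\xi}}{4}\Big)_\pm^d\ud\xi\ud\sigma(x),
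\end{equation}
and
\begin{equation}\label{eq:Weyl-abs}
 \lim_{n\to\infty}n|\lambda_n|^d=\lim_{n\to\infty}n\,a_n(K;L^2(\sigma))^d=C_++C_-.
\end{equation}
\end{theorem}

For a Lipschitz domain, (3) says that the local graph functions lie in $W^{2,d}$. For surfaces in $\R^3$, with mean curvature $H=\frac12\tr A$, we have
\begin{equation*}
 C_++C_-=\frac1{128\pi}\int_\Gamma(3H^2-\det A)\ud\sigma .
\end{equation*}
Thus the eigenvalues are $O(n^{-1/2})$ exactly when the surface has finite bending energy. We add three remarks on the context.

\begin{enumerate}[\rm(a)]
 \item For regular surfaces in $\R^3$ the asymptotic formulas are known. Miyanishi \cite{Miy} proved \eqref{eq:Weyl-abs} for $C^{2,\alpha}$ boundaries, and Miyanishi and Rozenblum \cite{MR} proved \eqref{eq:Weyl} for smooth ones. What is new in Theorem \ref{thm:main} is the necessary and sufficient hypothesis. It allows unbounded curvature, discontinuous normals, and boundaries that are not locally graphs. An example is the image of a hyperplane, near the origin, under the map that rotates $x$ by the angle $\log\log(1/|x|)$ in a plane containing the normal. We know of no earlier result for $d\geq2$ that derives Sobolev regularity of the boundary from the eigenvalues. For plane curves, the Hilbert--Schmidt case is a known description of the Weil--Petersson class \cite{TT}.

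 \item Hofmann, Mitrea and Taylor \cite{HMT} related $\nu\in\mathrm{VMO}$ to the compactness of $K$ together with that of the commutators of $\nu$ with the Riesz transforms. Theorem \ref{thm:main} is the counterpart at the critical index, and it uses $K$ alone. The commutator theorems of \cite{Hyt:Sp,Hyt:rough} do not apply to $K$, which is not a commutator. Its kernel also vanishes on flat parts of $\Gamma$ and has no a priori continuity in $y$.

 \item As in \cite{Hyt:rough}, our argument starts from a bound on the whole sequence. We do not prove that a finite \emph{lower} limit of $n^{1/d}|\lambda_n|$ alone implies (3).
\end{enumerate}

The equivalence in Theorem \ref{thm:main} is the critical case of the next result. Here $B_Q$ is a ball around the dyadic cube $Q$ of $\Gamma$, and $\osc$ denotes mean oscillation.

\begin{theorem}\label{thm:Lorentz}
Let $d\geq2$, let $\Omega\subset\R^{d+1}$ be admissible, and let $p\in(\frac32,\infty)$, $q\in[1,\infty]$. The following are equivalent:
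\begin{enumerate}[\rm(1)]
 \item $K$ is compact on $H^{1/2}(\Gamma)$ and $\{\lambda_n\}\in\ell^{p,q}$;
 \item $K$ extends to an operator of class $S^{p,q}(L^2(\sigma))$;
 \item $\{\osc(\nu,B_Q)\}_{Q\in\D}\in\ell^{p,q}$.
\end{enumerate}
For $q=p$, condition {\rm(3)} is equivalent to
\begin{equation}\label{eq:Besov}
 \iint_{\Gamma\times\Gamma}\frac{|\nu(x)-\nu(y)|^p}{|x-y|^{2d}}\ud\sigma(x)\ud\sigma(y)<\infty .
\end{equation}
\end{theorem}

For example, a $C^{1,\alpha}$ boundary has $|\lambda_n|=O(n^{-\alpha/d})$; earlier bounds under H\"older conditions are in \cite{FKM}. The cut-off phenomenon of Janson and Wolff \cite{JW} takes a sharp form.

\begin{corollary}\label{cor:ball}
Let $d\geq 2$, let $\Omega\subset\R^{d+1}$ be admissible, and let $K$ be compact on $H^{1/2}(\Gamma)$. Then
\begin{equation}\label{eq:ball}
 \limsup_{n\to\infty}n^{1/d}|\lambda_n|\geq\frac{d-1}4\Big(\frac2{d!}\Big)^{1/d}.
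\end{equation}
If $\Omega$ is a Lipschitz domain, equality holds if and only if it is a ball.
\end{corollary}

In particular $\sum|\lambda_n|^d=\infty$, and the ball is determined by its spectrum among Lipschitz domains with connected boundary. It also follows that $K$ never has finite rank. This settles, for all admissible domains, a question raised in \cite{KPS}. For $C^{2,\alpha}$ surfaces in $\R^3$ such conclusions are due to \cite{Miy}.

\subsection{Key ingredient of the proof: testing in the energy space}

The main step is to recover geometry from eigenvalues. We multiply the kernel by $|x-y|^{d+1}$ and integrate it against a bump function in $y$. The result is an affine function of $x$, whose size on $\Gamma$ measures how far $\Gamma$ is from a hyperplane. The multiplication is carried out by a Fourier expansion, an idea of Janson \cite{Janson}.

The eigenvalues are singular values in $H^{1/2}$, and not in $L^2$, so the testing has to be done in $H^{1/2}$. Our test functions in $x$ have no cancellation, and in the dual space they do not form a Bessel sequence. Lemma \ref{lem:test} shows that the resulting loss is affordable for $p>\frac32$. This range includes $p=2$, which is needed in $\R^3$.

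Section \ref{sec:prelim} collects definitions and known tools. Sections \ref{sec:upper} and \ref{sec:lower} prove the upper and lower bounds, Section \ref{sec:Weyl} the exact asymptotics, and Section \ref{sec:ball} Corollary \ref{cor:ball}.

\section{Definitions and preliminaries}\label{sec:prelim}

Throughout, $d\geq2$, and implicit constants may depend on $\Omega,p,q$. We rescale so that $\operatorname{diam}\Gamma=1$.

\subsection{Admissible domains}

Let $\sigma$ be $d$-dimensional Hausdorff measure on $\Gamma$. For a ball $B$ of $\Gamma$, write $u_B:=\fint_Bu\ud\sigma$ and
\begin{equation*}
 \osc_r(u,B):=\Big(\fint_B|u-u_B|^r\ud\sigma\Big)^{1/r},\qquad\osc:=\osc_1 .
\end{equation*}
Admissibility means the following, for all $x\in\Gamma$ and $0<t\leq1$, with $B=\Gamma\cap B(x,t)$:
\begin{enumerate}[\rm({A}1)]
 \item $\sigma(B)\sim t^d$;
 \item $B(x,t)$ contains a ball of radius $ct$ in $\Omega$ and another one in $\R^{d+1}\setminus\overline\Omega$;
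 \item $\osc(u,B)\lesssim t\,(\fint_{CB}(\operatorname{lip}u)^d\ud\sigma)^{1/d}$ for all Lipschitz functions $u$ on $\Gamma$.
\end{enumerate}
Here $\operatorname{lip}u$ is the pointwise lower Lipschitz constant. We write $\nu\in\dot M^{1,d}(\Gamma)$ if there is $h\in L^d(\sigma)$ such that, outside a null set,
\begin{equation}\label{eq:Haj}
 |\nu(x)-\nu(y)|\leq|x-y|\,(h(x)+h(y)).
\end{equation}

By (A1), (A2) and the structure theory of sets of finite perimeter \cite[4.5]{Fed}, almost every $y\in\Gamma$ lies in the reduced boundary, and the Gauss--Green formula holds. At such $y$, the blow-ups of $\Omega$ converge in measure to the half-space with outer normal $\nu(y)$. By (A2), $\nu(y)^\perp$ is then a true tangent plane. Hence $u=\pair{\cdot}{e}$ satisfies $\operatorname{lip}u(y)\leq|e-\nu(y)|$ for every vector $e$.

Fix $r:=8d$ and $s:=9d/10$. The Morrey and Sobolev inequalities of \cite[Theorem 5.1]{HK} give a constant $\Lambda$ such that, for balls $B$ of radius $t$,
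\begin{align}
 \sup_{x,y\in B}|\pair{x-y}{\nu_{\Lambda B}}|&\lesssim t\,\osc_r(\nu,\Lambda B),\label{eq:height}\\
 \osc_r(\nu,B)&\lesssim t\Big(\fint_{5B}h^s\ud\sigma\Big)^{1/s}\quad\text{if \eqref{eq:Haj} holds}.\label{eq:Sob}
\end{align}

\subsection{Cubes and oscillations}

Let $\D=\bigcup_{j\geq0}\D_j$ be a system of dyadic cubes on $\Gamma$ \cite{DS}, with $\D_0=\{\Gamma\}$. For $Q\in\D_j$, put $\ell_Q:=2^{-j}$, so that $\operatorname{diam}Q\lesssim\ell_Q$ and $\sigma(Q)\sim\ell_Q^d$. Choose $z_Q\in Q$. Let $B_Q:=\Gamma\cap B(z_Q,c_0\ell_Q)$, with $c_0$ so large that $B_Q$ contains all points of $\Gamma$ within distance $2\ell_Q$ of $Q$. For $u\geq0$ and $t>0$,
\begin{equation}\label{eq:count}
 \#\{Q:\ell_Q\inf_Qu>t\}\lesssim\int_\Gamma\sum_{j:\,2^j<u/t}2^{jd}\ud\sigma\lesssim t^{-d}\|u\|_{L^d}^d .
\end{equation}

The next lemma is standard; compare \cite{Hyt:Sp,RS}.

\begin{lemma}\label{lem:Car}
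Let $C,\rho\in[1,\infty)$, $p\in(1,\infty)$ and $q\in[1,\infty]$. The operator
\begin{equation*}
 \Car_\rho\beta(Q):=\sum_{m\geq0}\Big(2^{-md}\sum_{R\subset CB_Q,\ \ell_R=2^{-m}\ell_Q}|\beta_R|^\rho\Big)^{1/\rho}
\end{equation*}
is bounded on $\ell^{p,q}(\D)$. For bounded $u$, the condition $\{\osc_\rho(u,CB_Q)\}\in\ell^{p,q}$ does not depend on $\rho$ or $C$.
\end{lemma}

\begin{proof}
The inner sum has $O(2^{md})$ terms, and for fixed $m$ each $R$ occurs for boundedly many $Q$. So the $m$th term has norm $O(2^{-md/\max(p,\rho)})$ on $\ell^p$. Sum in $m$ and interpolate.

The ball $CB_Q$ lies in $B_{Q'}$ for an ancestor $Q'$ a bounded number of generations up, which gives independence of $C$. Telescoping the averages of $u$ over the cubes containing a point gives, for a suitable $C$,
\begin{equation*}
 \osc_\rho(u,B_Q)\lesssim\osc(u,CB_Q)+\Car_\rho(\{\osc(u,B_R)\}_R)(Q).\qedhere
\end{equation*}
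\end{proof}

We quote two deeper results. Put $[u]_{\rho,Q}:=(\fint_{B_Q}|u|^\rho\ud\sigma)^{1/\rho}$.

\begin{proposition}[\cite{RS}; {\cite[Section 7]{Hyt:Sp}}]\label{prop:NWO}
Let $p\in(1,\infty)$ and $q\in[1,\infty]$, and let $u_Q,v_Q$ vanish outside $B_Q$. The operator with kernel $\sum_Q\ell_Q^{-d}u_Q(x)v_Q(y)$ has $S^{p,q}(L^2)$ norm at most a constant times $\|\{[u_Q]_{4,Q}[v_Q]_{4,Q}\}\|_{\ell^{p,q}}$. The same holds on $\R^d$, with the usual dyadic cubes and $5Q$ in place of $B_Q$.
\end{proposition}

\begin{proposition}[{\cite[Theorem 1.4]{BoS}}; see also \cite{Hyt:Sp}]\label{prop:BS}
Under {\rm(A1)} and {\rm(A3)}, a function $u\in L^1(\sigma)$ belongs to $\dot M^{1,d}(\Gamma)$ if and only if $\{\osc(u,B_Q)\}\in\ell^{d,\infty}$.
\end{proposition}

\subsection{The operator and its eigenvalues}

Let $\dot H^1$ be the completion of $C_c^\infty(\R^{d+1})$ in the norm $\|\nabla F\|_2$. By the trace theorem of Jonsson and Wallin \cite{JoW}, restriction to $\Gamma$ (through Lebesgue values) maps $\dot H^1$ onto $\HH:=H^{1/2}(\Gamma)$, and the quotient norm satisfies
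\begin{equation}\label{eq:trace}
 \|v\|_\HH^2\sim\|v\|_{L^2}^2+\iint_{\Gamma\times\Gamma}\frac{|v(x)-v(y)|^2}{|x-y|^{d+1}}\ud\sigma(x)\ud\sigma(y).
\end{equation}
We equip $\HH$ with the quotient norm. Principal values are taken with smooth radial cut-offs. The next two lemmas are forms of the symmetrisation principles of Plemelj and Krein (see \cite{KPS}). We include the proofs because $\Gamma$ is rough.

\begin{lemma}\label{lem:sym}
For $F\in C_c^\infty(\R^{d+1})$, the truncated integrals defining $KF$ converge boundedly almost everywhere on $\Gamma$. The operator $K$ extends to a bounded self-adjoint operator on $\HH$.
\end{lemma}

\begin{proof}
Let $P$ be the bounded self-adjoint operator on $\dot H^1$ with quadratic form $\int_\Omega|\nabla F|^2$. For $F\in C_c^\infty$, it is the continuous function
\begin{equation*}
 PF(x)=\Delta^{-1}\operatorname{div}(1_\Omega\nabla F)(x)=\frac1{\omega_d}\int_\Omega\frac{\pair{x-y}{\nabla F(y)}}{|x-y|^{d+1}}\ud y .
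\end{equation*}
Apply Gauss--Green to the field $\omega_d^{-1}F(y)(y-x)|y-x|^{-d-1}$ times a radial cut-off around $x$. The term in which the derivative falls on the cut-off is the integral over $\Omega$ of $F$ against a radial approximate identity. It stays bounded, and tends to $\frac12F(x)$ on the reduced boundary. Thus $KF=(\frac12F-PF)|_\Gamma$.

Suppose that $F\in\dot H^1$ has zero trace. Gauss--Green, extended by density, gives $\nabla(1_\Omega F)=1_\Omega\nabla F$. Hence $PF=1_\Omega F$, and this has zero trace because $|PF|\leq|F|$. So the kernel of the trace is invariant under $P$, and $\frac12-P$ induces a self-adjoint operator on the quotient $\HH$.
\end{proof}

Let $S_0$ be the class of operators with $a_n=o(n^{-1/d})$. It is the closure of the finite rank operators in $S^{d,\infty}$.

\begin{lemma}\label{lem:Schur}
Suppose that $K$ extends to a compact operator $K_2$ on $L^2(\sigma)$. Then $K$ is compact on $\HH$, and there is an orthonormal system $(e_n)$ in $L^2(\sigma)$ with $\pair{K_2e_n}{e_n}=\lambda_n$. If $K_2-K_2^*\in S_0$, then $K_2-\sum_n\lambda_ne_n\otimes e_n\in S_0$.
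\end{lemma}

\begin{proof}
Let $\iota:\HH\to L^2$ be the inclusion. Then $\iota^*$ has dense range and $K\iota^*=\iota^*K_2^*$. Given $\delta>0$, there is a $K_2^*$-invariant closed subspace $V$ of finite codimension on which $K_2^*$ has spectral radius at most $\delta$. For $g\in V$, we get $\limsup_m\|K^m\iota^*g\|^{1/m}\leq\delta$. Hence the spectral projection of $K$ for $\{|t|>\delta\}$ annihilates $\iota^*V$, and so has finite rank. Thus $K$ is compact.

Obtain $(e_n)$ by orthonormalising in $L^2$ the eigenvectors of $K$ for the non-zero $\lambda_n$. Let $\Pi$ be the projection onto their closed span. The matrix of $K_2$ in this system is upper triangular with diagonal $(\lambda_n)$. By the spectral theorem and the density of $\HH$ in $L^2$, we have $K_2=\Pi K_2$. Therefore, with $Y:=K_2-K_2^*$,
\begin{equation*}
 K_2-\sum_n\lambda_ne_n\otimes e_n=\Pi Y(1-\Pi)+\mathcal U(\Pi Y\Pi),
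\end{equation*}
where $\mathcal U$ takes the strictly upper triangular part of a matrix. By Macaev's theorem \cite{GK}, $\mathcal U$ is bounded on $S^p$ for $1<p<\infty$. By interpolation it is bounded on $S^{d,\infty}$. It preserves $S_0$, since $S^{3/2}$ is a dense subspace of $S_0$.
\end{proof}

From now on we write $K$ for $K_2$ as well.

\section{Upper bounds}\label{sec:upper}

Fix a radial $G\in C_c^\infty(\{\frac12<|w|<2\})$ on $\R^{d+1}$ such that
\begin{equation}\label{eq:G}
 \frac{1}{\omega_d|w|^{d+1}}=\sum_{j\in\mathbb Z}2^{j(d+1)}G(2^jw),
\end{equation}
and write $G(w)=\int\hat G(\xi)e^{i\xi\cdot w}\ud\xi$. Put $\alpha_Q:=\osc_r(\nu,\Lambda B_Q)$.

\begin{proposition}\label{prop:upper}
Let $p\in(1,\infty)$, $q\in[1,\infty]$ and $\{\alpha_Q\}\in\ell^{p,q}$. Then $K\in S^{p,q}(L^2(\sigma))$, and for $a,b\in L^\infty(\sigma)$,
\begin{equation*}
 \|aKb\|_{S^{p,q}}\lesssim\|\{\alpha_Q[a]_{8,Q}[b]_{8,Q}\}\|_{\ell^{p,q}}.
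\end{equation*}
\end{proposition}

\begin{proof}
The partial sums of \eqref{eq:G} over $0\leq j\leq J$ define smooth truncations $K_J$ of $K$, with kernels
\begin{equation}\label{eq:expand}
 \int\hat G(\xi)\sum_{\ell_Q\geq2^{-J}}\ell_Q^{-d}\,
 1_Q(x)e^{i\xi\cdot x/\ell_Q}\,\frac{\pair{y-x}{\nu(y)}}{\ell_Q}\,
 1_{B_Q}(y)e^{-i\xi\cdot y/\ell_Q}\ud\xi .
\end{equation}
With $z=z_Q$ and $\bar\nu=\nu_{\Lambda B_Q}$, we have
\begin{equation*}
 \pair{y-x}{\nu(y)}=\pair{y-z}{\nu(y)}-\pair{x-z}{\bar\nu}-\sum_{i=1}^{d+1}(x_i-z_i)(\nu_i(y)-\bar\nu_i).
\end{equation*}
By \eqref{eq:height}, each of these $d+3$ terms is a product $u(x)v(y)$ with $[u]_{8,Q}[v]_{8,Q}\lesssim\ell_Q\alpha_Q$. The exponentials have modulus one. H\"older's inequality and Proposition \ref{prop:NWO}, applied for each $\xi$, give the asserted bound for $aK_Jb$, uniformly in $J$. By Lemma \ref{lem:sym}, $K_JF\to KF$ in $L^2$ for smooth $F$. Hence $K_J\to K$ strongly, and the bound passes to the limit.
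\end{proof}

Let $M$ be the uncentred maximal operator on $\Gamma$.

\begin{corollary}\label{cor:critical}
Suppose that \eqref{eq:Haj} holds, and put $h^*:=h+(Mh^s)^{1/s}\in L^d(\sigma)$. Then $K\in S^{d,\infty}(L^2(\sigma))$, and
\begin{equation}\label{eq:small}
 \|1_ZK\|_{S^{d,\infty}}+\|K1_Z\|_{S^{d,\infty}}\to0\quad\text{as }\sigma(Z)\to0 .
\end{equation}
Moreover, for almost every $y\in\Gamma$ and every $x\in\Gamma$,
\begin{equation}\label{eq:second}
 |\pair{x-y}{\nu(y)}|\lesssim|x-y|^2h^*(y).
\end{equation}
\end{corollary}

\begin{proof}
By \eqref{eq:Sob}, we have $\alpha_Q[1_Z]_{8,Q}\lesssim\ell_Q\inf_Q\big(h^*(M1_Z)^{1/8}\big)$. Proposition \ref{prop:upper} and \eqref{eq:count} therefore bound both norms in \eqref{eq:small} by $\|h^*(M1_Z)^{1/8}\|_{L^d}$. This is finite for $Z=\Gamma$. It tends to zero with $\sigma(Z)$, because $M1_Z\leq1$ and $M1_Z\to0$ in measure.

For \eqref{eq:second}, take $B=\Gamma\cap B(y,2|x-y|)$. Then \eqref{eq:Haj} gives $|\nu(y)-\nu_{\Lambda B}|\lesssim|x-y|h^*(y)$, while \eqref{eq:height} and \eqref{eq:Sob} give $|\pair{x-y}{\nu_{\Lambda B}}|\lesssim|x-y|^2h^*(y)$.
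\end{proof}

\section{Lower bounds in the energy space}\label{sec:lower}

\begin{lemma}\label{lem:test}
Fix $C\geq1$. For each $Q\in\D$, let $F_Q\in C_c^\infty(\R^{d+1})$ and $g_Q\in L^\infty(\sigma)$ vanish outside $B(z_Q,C\ell_Q)$, with
\begin{equation*}
 |\nabla^kF_Q|\leq\ell_Q^{-k}\quad(k=0,1,2),\qquad|g_Q|\leq1 .
\end{equation*}
Then, for $p\in(\frac32,\infty)$, $q\in[1,\infty]$ and $T\in S^{p,q}(\HH)$,
\begin{equation*}
 \Big\|\Big\{\ell_Q^{-d}\int_\Gamma g_Q\,T(F_Q|_\Gamma)\ud\sigma\Big\}_Q\Big\|_{\ell^{p,q}}\lesssim\|T\|_{S^{p,q}(\HH)},
\end{equation*}
uniformly in the choice of $F_Q$ and $g_Q$.
\end{lemma}

\begin{proof}
The sequence in question is $\{\varphi_Q(Tf_Q)\}$, where
\begin{equation*}
 f_Q:=\ell_Q^{-\frac{d-1}2}F_Q|_\Gamma,\qquad\varphi_Q(v):=\ell_Q^{-\frac{d+1}2}\int_\Gamma g_Qv\ud\sigma .
\end{equation*}

\emph{The vectors $f_Q$.} Given finitely many numbers $c_Q$, put
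\begin{equation*}
 U_j:=\sum_{Q\in\D_j}c_Q\ell_Q^{-\frac{d-1}2}F_Q,\qquad\gamma_j^2:=\sum_{Q\in\D_j}|c_Q|^2 .
\end{equation*}
Bounded overlap gives $\|U_j\|_2\lesssim2^{-j}\gamma_j$ and $\|\Delta U_j\|_2\lesssim2^j\gamma_j$ in $L^2(\R^{d+1})$. Integrating by parts, $|\pair{\nabla U_i}{\nabla U_j}|\lesssim2^{-|i-j|}\gamma_i\gamma_j$. Hence
\begin{equation}\label{eq:Bessel}
 \Big\|\sum_Qc_Qf_Q\Big\|_\HH^2\lesssim\sum_Q|c_Q|^2 .
\end{equation}

\emph{The functionals $\varphi_Q$.} For $R\neq\Gamma$, let $\Xi_R(v):=\ell_R^{(d-1)/2}\osc_2(v,CB_R)$, and let $\Xi_\Gamma(v):=\|v\|_{L^2}$. By \eqref{eq:trace},
\begin{equation*}
 \sum_R\Xi_R(v)^2\lesssim\|v\|_\HH^2 .
\end{equation*}
For $Q\in\D_j$, let $Q^m$ be its $m$th ancestor, and write
\begin{equation*}
 v=(v-v_Q)+\sum_{m=1}^j(v_{Q^{m-1}}-v_{Q^m})+v_\Gamma .
\end{equation*}
Insert this into $\varphi_Q$. Give the first term the index $m=0$, and join the last term to the one with $m=j$. We obtain linear functionals with $\varphi_Q=\sum_{m=0}^j\varphi_Q^m$ and
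\begin{equation*}
 |\varphi_Q^m(v)|\lesssim2^{-m(d-1)/2}\,\Xi_{Q^m}(v).
\end{equation*}
Put $\varphi_Q^m:=0$ for $m>j$. A cube is the $m$th ancestor of $O(2^{md})$ cubes, so
\begin{equation}\label{eq:loss}
 \|\varphi_Q^m\|\lesssim2^{-m(d-1)/2},\qquad\sum_Q|\varphi_Q^m(v)|^2\lesssim2^m\|v\|_\HH^2 .
\end{equation}

\emph{Interpolation.} Let $\Phi_mT:=\{\varphi_Q^m(Tf_Q)\}_Q$. By \eqref{eq:Bessel}, we have $\|f_Q\|_\HH\lesssim1$ and $\sum_Q\|Tf_Q\|_\HH^2\lesssim\|T\|_{S^2}^2$. With the first bound in \eqref{eq:loss}, this gives
\begin{equation*}
 \|\Phi_m\|_{S^\infty\to\ell^\infty}+\|\Phi_m\|_{S^2\to\ell^2}\lesssim2^{-m(d-1)/2}.
\end{equation*}
For $T$ of rank one, apply Cauchy--Schwarz, \eqref{eq:Bessel} and the second bound in \eqref{eq:loss}. This gives $\|\Phi_m\|_{S^1\to\ell^1}\lesssim2^{m/2}$. By complex interpolation,
\begin{equation*}
 \|\Phi_m\|_{S^{3/2}\to\ell^{3/2}}\lesssim2^{m(\frac16-\frac{d-1}3)}\leq2^{-m/6}.
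\end{equation*}
So $\sum_m\Phi_m$ is bounded from $S^{3/2}$ to $\ell^{3/2}$ and from $S^\infty$ to $\ell^\infty$. Real interpolation completes the proof.
\end{proof}

Let $B_Q^*:=\Gamma\cap B(z_Q,c_1\ell_Q)$, where $c_1$ is a large multiple of $c_0$. In the rest of this section we may ignore finitely many cubes, so all cubes are assumed to be small.

\begin{proposition}\label{prop:beta}
Let $p\in(\frac32,\infty)$, $q\in[1,\infty]$ and $K\in S^{p,q}(\HH)$. There are hyperplanes $L_Q$ such that the numbers
\begin{equation*}
 \beta_Q:=\frac1{\ell_Q}\fint_{B_Q^*}\dist(x,L_Q)\ud\sigma(x)
\end{equation*}
form a sequence in $\ell^{p,q}$.
\end{proposition}

\begin{proof}
Write $\ell=\ell_Q$. By (A1), there is $z'\in\Gamma$ with $(c_1+2)\ell\leq|z'-z_Q|\lesssim\ell$. By (A2), $B(z',\ell)$ contains a ball of radius $c\ell$ in $\Omega$ and one outside $\overline\Omega$. Let $\rho\geq0$ be a standard bump function adapted to the first ball, and let $w$ be the vector from the centre of the first ball to that of the second.

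The integral $\int_\Omega\rho(y-\tau w)\ud y$ has size $\ell^{d+1}$ at $\tau=0$ and vanishes at $\tau=1$. By Gauss--Green, its derivative in $\tau$ is $-\int_\Gamma\rho(y-\tau w)\pair{w}{\nu(y)}\ud\sigma(y)$. Since $|w|\leq2\ell$, some translate $F_Q=\rho(\cdot-\tau w)$ satisfies
\begin{equation*}
 |m_Q|\gtrsim\ell^d,\qquad m_Q:=\int_\Gamma F_Q\,\nu\ud\sigma .
\end{equation*}
It is supported in $\overline B(z',\ell)$, and we may normalise $\rho$ so that it obeys the bounds of Lemma \ref{lem:test}.

The function
\begin{equation*}
 u_Q(x):=\int_\Gamma\pair{y-x}{\nu(y)}F_Q(y)\ud\sigma(y)
\end{equation*}
is affine with gradient $-m_Q$. Let $L_Q$ be its zero set, and put $g_Q:=1_{B_Q^*}\operatorname{sgn}u_Q$. Then
\begin{equation*}
 \beta_Q\lesssim\ell^{-2d-1}\iint\pair{y-x}{\nu(y)}\,g_Q(x)F_Q(y)\ud\sigma(y)\ud\sigma(x).
\end{equation*}
In this integral $\ell\leq|x-y|\leq C\ell$. Fix $\Psi\in C_c^\infty(\R^{d+1})$ with $\Psi(w)=\omega_d|w|^{d+1}$ for $1\leq|w|\leq C$. Then $\pair{y-x}{\nu(y)}$ equals the kernel of $K$ times $\ell^{d+1}\Psi((x-y)/\ell)$. Expanding $\Psi$ as a Fourier integral, we find
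\begin{equation*}
 \beta_Q\lesssim\int|\hat\Psi(\xi)|\,\Big|\ell^{-d}\int_\Gamma g_Qe^{i\xi\cdot x/\ell}\,K\big(F_Qe^{-i\xi\cdot y/\ell}\big)\ud\sigma\Big|\ud\xi .
\end{equation*}
For fixed $\xi$, Lemma \ref{lem:test} bounds the $\ell^{p,q}$ norm of the inner expression by a constant times $(1+|\xi|)^2\|K\|_{S^{p,q}(\HH)}$. Since $\hat\Psi$ decays rapidly, Minkowski's inequality proves the claim.
\end{proof}

\begin{proposition}\label{prop:osc}
Under the assumptions of Proposition \ref{prop:beta}, $\{\osc(\nu,B_Q)\}\in\ell^{p,q}$.
\end{proposition}

\begin{proof}
We have $\beta_Q\to0$ uniformly as $\ell_Q\to0$. By (A1), every point of $\Gamma$ in $U_Q:=B(z_Q,\frac12c_1\ell_Q)$ lies within $O(\beta_Q^{1/(d+1)}\ell_Q)$ of $L_Q$. Removing this thin slab from $U_Q$ leaves two convex caps that do not meet $\Gamma$. By (A2), one of them lies in $\Omega$ and the other outside $\overline\Omega$. Let $N_Q$ be the unit normal of $L_Q$ pointing towards the exterior cap. At a point $x$ of the reduced boundary, the blow-up of $\Omega$ shows that $N_Q\to\nu(x)$ as $Q$ shrinks to $x$.

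Let $R$ be a child of $Q$, or a cube of the same generation that meets $B_Q$. We claim that
\begin{equation}\label{eq:angle}
 |N_Q-N_R|\lesssim\delta:=\beta_Q+\beta_R .
\end{equation}
The argument is the usual one for such coefficients \cite{DS}. By Chebyshev's inequality, at least half of $R$ lies within $C\delta\ell_Q$ of both $L_Q$ and $L_R$. If the two hyperplanes make an angle $\theta>0$, this half lies within $C\delta\ell_Q/\sin\theta$ of a $(d-1)$-plane. By (A1), its measure is then $O(\ell_Q^d\,\delta/\sin\theta)$. Hence $\sin\theta\lesssim\delta$. The normals cannot be nearly opposite: for $z\in R$, the point $z+\ell_RN_Q$ would then be both outside and inside $\Omega$. This proves \eqref{eq:angle}.

Let $x\in B_Q$ be a point of the reduced boundary. Summing \eqref{eq:angle} along the cubes containing $x$ gives
\begin{equation*}
 |\nu(x)-N_Q|\lesssim\beta_Q+\sum_{R\ni x,\ \ell_R\leq\ell_Q}\beta_R .
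\end{equation*}
Averaging over $B_Q$, we get $\osc(\nu,B_Q)\lesssim\Car_1\beta(Q)$. Lemma \ref{lem:Car} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lorentz} and of the equivalences in Theorem \ref{thm:main}]
Since $K$ is self-adjoint on $\HH$, condition (1) of Theorem \ref{thm:Lorentz} says that $K\in S^{p,q}(\HH)$. So (1) implies (3) by Proposition \ref{prop:osc}. Next, (3) implies (2) by Lemma \ref{lem:Car} and Proposition \ref{prop:upper}. Finally, (2) implies (1) by Lemma \ref{lem:Schur}, because the diagonal of an operator of class $S^{p,q}$ in an orthonormal system belongs to $\ell^{p,q}$.

The integral in \eqref{eq:Besov} is comparable to $\sum_Q\osc_p(\nu,B_Q)^p$, so the last assertion follows from Lemma \ref{lem:Car}. For Theorem \ref{thm:main}, take $(p,q)=(d,\infty)$ and apply Proposition \ref{prop:BS} to the components of $\nu$.
\end{proof}

\section{The exact asymptotics}\label{sec:Weyl}

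We now assume \eqref{eq:Haj} and follow the approximation method of Birman and Solomyak. Say that $T\in S^{d,\infty}$ has \emph{Weyl coefficients} $c_\pm$ if $T-T^*\in S_0$ and
\begin{equation*}
 t^d\,\#\{\text{eigenvalues of }\pm\tfrac12(T+T^*)\text{ exceeding }t\}\to c_\pm\quad\text{as }t\to0 .
\end{equation*}
In this case $n\,a_n(T)^d\to c_++c_-$. The coefficients add over finite orthogonal sums. By the Ky Fan inequalities, they are unchanged by perturbations in $S_0$. By the same inequalities, if $T_m\to T$ in $S^{d,\infty}$ and each $T_m$ has Weyl coefficients, then these converge to Weyl coefficients of $T$.

We use the following theorem of \cite{BiS}. Let $T$ be a classical pseudodifferential operator of order $-1$ on $\R^d$, with compactly supported kernel and real principal symbol $k$. For measurable $D$, the operator $1_DT1_D$ has Weyl coefficients
\begin{equation}\label{eq:BiS}
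 (2\pi)^{-d}\,\big|\{(x,\xi):x\in D,\ \pm k(x,\xi)>1\}\big| .
\end{equation}
For a subset $E$ of a hypersurface, let $C_\pm(E)$ be the expression in \eqref{eq:Weyl} with the outer integral taken over $E$.

\begin{lemma}\label{lem:graph}
Let $E$ be a compact subset of a $C^2$ graph. The double layer operator of the graph, compressed to $L^2(E)$, has Weyl coefficients $C_\pm(E)$.
\end{lemma}

\begin{proof}
Write $X(x)=(x,\phi(x))$ with $\phi\in C_c^2(\R^d)$, and $E=X(D)$. Put $J=(1+|\nabla\phi|^2)^{1/2}$, and choose coordinates so that the normal is $(\nabla\phi,-1)/J$. The operator is unitarily equivalent to the operator $T_\phi$ on $L^2(D)$ with kernel
\begin{equation*}
 \frac{J(x)^{1/2}}{J(y)^{1/2}}\cdot\frac{\phi(x)-\phi(y)-\nabla\phi(y)\cdot(x-y)}{\omega_d|X(x)-X(y)|^{d+1}} .
\end{equation*}

Suppose first that $\phi$ is smooth. Then $T_\phi$ is the compression of a classical pseudodifferential operator of order $-1$, as in \cite{MR}. In orthonormal coordinates $u$ on the tangent plane, the leading part of its kernel is $\pair{Au}{u}/(2\omega_d|u|^{d+1})$. The Riesz kernel $2u_i/(\omega_d|u|^{d+1})$ has Fourier transform $-\mathrm i\,\xi_i/|\xi|$. Differentiating in $\xi$, we find the principal symbol
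\begin{equation*}
 k(x,\xi)=\frac{|\xi|^2\tr A_x-\pair{A_x\xi}{\xi}}{4|\xi|^3}.
\end{equation*}
In polar coordinates, \eqref{eq:BiS} becomes $C_\pm(E)$.

The quantities $C_\pm(X(D))$ are continuous in $\phi\in C^2$. It therefore remains to show that, on bounded subsets of $C^2$,
\begin{equation}\label{eq:cont}
 \|T_\phi-T_\psi\|_{S^{d,\infty}}\lesssim\|\phi-\psi\|_{C^2}.
\end{equation}
Expand $T_\phi$ as in \eqref{eq:expand}, using the Euclidean dyadic cubes $Q$ of bounded size that meet $D$, with $x\in Q$ and $y\in5Q$. Let $x_Q$ be the centre of $Q$.

The numerator $\phi(x)-\phi(y)-\nabla\phi(y)\cdot(x-y)$ does not change if we subtract from $\phi$ its first order Taylor polynomial at $x_Q$. It is thus a sum of boundedly many products $u(x)v(y)$, each linear in $\phi$ and of size $O(\ell_Q^2\|\phi\|_{C^2})$. The other factors are $J^{\pm1/2}$ and $\exp(\pm i\xi\cdot(X-X(x_Q))/\ell_Q)$. On $5Q$, they change by $O((1+|\xi|)\|\phi-\psi\|_{C^1})$ when $\phi$ is replaced by $\psi$.

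So for each $\xi$, the difference is a bounded number of sums as in Proposition \ref{prop:NWO}, with coefficients $O((1+|\xi|)\ell_Q\|\phi-\psi\|_{C^2})$. Since $\{\ell_Q\}\in\ell^{d,\infty}$ for these cubes, integration against $|\hat G(\xi)|$ gives \eqref{eq:cont}.
\end{proof}

\begin{lemma}\label{lem:Lusin}
For every $\eps>0$, there are disjoint compact sets $E_1,\dots,E_N\subset\Gamma$ with $\sigma(\Gamma\setminus\bigcup E_i)<\eps$, such that each $E_i$ lies in a rotated $C^2$ graph whose unit normal equals $\nu$ on $E_i$.
\end{lemma}

\begin{proof}
Choose a compact set $E$ of nearly full measure on which $h^*$ is bounded and \eqref{eq:Haj} and \eqref{eq:second} hold everywhere. These two inequalities are the hypotheses of Whitney's extension theorem \cite[Chapter VI]{Stein} for a function $u\in C^{1,1}(\R^{d+1})$ with $u=0$ and $\nabla u=\nu$ on $E$. By the implicit function theorem, $E$ is covered by finitely many $C^{1,1}$ graphs with normal $\nu$ on $E$.

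A $C^{1,1}$ function agrees, together with its gradient, with a $C^2$ function outside a set of arbitrarily small measure \cite[3.1.15]{Fed}. Make the resulting pieces disjoint and pass to compact subsets.
\end{proof}

Almost everywhere on $E_i$, the approximate tangential derivative $A$ of $\nu$ therefore exists and equals the shape operator of the graph. By \eqref{eq:Haj}, $|A|\leq2h$ almost everywhere.

\begin{proof}[Proof of \eqref{eq:Weyl} and \eqref{eq:Weyl-abs}]
Take the sets of Lemma \ref{lem:Lusin} and put $E=\bigcup E_i$. By \eqref{eq:second}, the kernel of $K$ is integrable on $\Gamma\times\Gamma$, so no principal value is needed. Hence $1_{E_i}K1_{E_i}$ is the operator of Lemma \ref{lem:graph}.

For $i\neq j$, the sets $E_i$ and $E_j$ are at positive distance. The kernel of $1_{E_i}K1_{E_j}$ is therefore $\pair{y-x}{\nu(y)}\Psi(x-y)$ for some $\Psi\in C_c^\infty$. Expanding $\Psi$ as a Fourier integral shows that this operator is of trace class, and so lies in $S_0$.

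Consequently $1_EK1_E$ has Weyl coefficients $C_\pm(E)$. As $\eps\to0$, these numbers tend to $C_\pm$ because $A\in L^d$, and $1_EK1_E\to K$ in $S^{d,\infty}$ by \eqref{eq:small}. Thus $K$ has Weyl coefficients $C_\pm$, which proves the formula for $a_n(K)$.

In particular, $K-K^*\in S_0$. By Lemma \ref{lem:Schur}, the self-adjoint operator $\sum_n\lambda_ne_n\otimes e_n$ differs from $K$ by an element of $S_0$, and so has the same Weyl coefficients. This is \eqref{eq:Weyl}, and it implies the formula for $|\lambda_n|$.
\end{proof}

\section{The ball as the extremal domain}\label{sec:ball}

\begin{proof}[Proof of Corollary \ref{cor:ball}]
If the upper limit is infinite, there is nothing to prove. Otherwise Theorem \ref{thm:main} applies, and we have to bound $C_++C_-$ from below. We adapt the classical Gauss map argument.

Let $\Gamma_+$ be the set of points of $\Gamma$ at which $\overline\Omega$ has a supporting hyperplane. For $Z\subset\Gamma$, let $\mathcal N(Z)\subset\mathbb S^d$ be the set of outer normals of the supporting hyperplanes at points of $Z$. Then $\mathcal N(\Gamma_+)=\mathbb S^d$. At almost every $y\in\Gamma_+$, the only such normal is $\nu(y)$. Moreover $A_y\geq0$ almost everywhere on $\Gamma_+$, as one sees at density points of the sets in Lemma \ref{lem:Lusin}.

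We claim that $\mathcal N$ maps null sets to null sets. Let $\sigma(Z)=0$, and let $U\supset Z$ be open in $\Gamma$ and of small measure. Take a Whitney cover of $U$ by balls $B_i$ of radii $t_i$, such that the balls $10\Lambda B_i$ lie in $U$ and have bounded overlap. By \eqref{eq:Sob}, the numbers $\delta_i:=\osc_r(\nu,2\Lambda B_i)$ satisfy
\begin{equation*}
 \sum_i\delta_i^d\lesssim\int_Uh^d\ud\sigma ,
\end{equation*}
so they are all small. By \eqref{eq:height}, $2B_i$ lies in a slab of width $O(\delta_it_i)$. By (A2), $\Omega$ contains one of the two caps that this slab cuts from the corresponding Euclidean ball. A supporting normal at a point of $B_i$ is therefore within $O(\delta_i)$ of a normal of the slab. Hence $\mathcal N(Z)$ has measure $O(\sum_i\delta_i^d)$, which can be made arbitrarily small. This proves the claim.

The area formula on the sets of Lemma \ref{lem:Lusin} now gives
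\begin{equation*}
 \int_{\Gamma_+}\det A\ud\sigma\geq\omega_d .
\end{equation*}
Where $A\geq0$, Jensen's inequality and the inequality between the arithmetic and geometric means give
\begin{equation}\label{eq:Jensen}
 \fint_{|\xi|=1}\Big(\frac{\tr A-\pair{A\xi}{\xi}}4\Big)^d\ud\xi
 \geq\Big(\frac{d-1}4\cdot\frac{\tr A}d\Big)^d\geq\Big(\frac{d-1}4\Big)^d\det A .
\end{equation}
Equality throughout holds only for scalar $A$. Since $\omega_{d-1}\omega_d/(d(2\pi)^d)=2/d!$, we conclude that $C_+\geq\frac2{d!}(\frac{d-1}4)^d$. This proves \eqref{eq:ball}, and for a ball every step is an equality.

Suppose that equality holds in \eqref{eq:ball}. Then $A$ is scalar almost everywhere on $\Gamma_+$, by \eqref{eq:Jensen}. Almost everywhere off $\Gamma_+$, we have $\pair{A\xi}{\xi}=\tr A$ for all unit vectors $\xi$, which forces $A=0$ because $d\geq2$. Thus $A=aI$ almost everywhere, for some function $a$.

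If $\Omega$ is Lipschitz, work in a graph chart $X(x)=(x,\phi(x))$. Then $\nu\circ X\in W^{1,d}_{\mathrm{loc}}$ and $\partial_j(\nu\circ X)=a\,\partial_jX$. In particular $\partial_j\nu_i=a\delta_{ij}$ for $i,j\leq d$. Choosing $i\neq j$, we get $\partial_ja=\partial_i\partial_j\nu_i=0$ in the sense of distributions. As $\Gamma$ is connected, both $a$ and $\nu(x)-ax$ are constant on $\Gamma$. Also $a\neq0$, since $C_+>0$. So the closed hypersurface $\Gamma$ lies in a sphere, and $\Omega$ is a ball.
\end{proof}

\subsection*{AI declaration}
This paper was written by an AI system and has not been refereed.

\end{document}
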